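\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathsf T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\sP}{\mathsf P}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\spt}{\operatorname{supp}}
\newcommand{\step}[1]{\bigskip\noindent\textbf{#1}}

\begin{document}

\title{Smoothness of the free boundary in nonlinear kinetic Fokker--Planck equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A kinetic equation with a porous medium diffusion in velocity has solutions whose support is limited by a free boundary in the phase space. We prove that this free boundary is $C^\infty$, and that the pressure is $C^\infty$ up to it, wherever the pressure is uniformly close to a planar front. This holds in every dimension, for every exponent $m>1$ and every smooth force. It includes the characteristic points, where the diffusion is tangent to the free boundary. We deduce that, in a potential well or on the torus, every solution with a bounded, compactly supported initial datum becomes smooth up to its free boundary after a finite time. In a strongly convex well, and also without force in the whole range $1<m<1+1/d$, the pressure becomes concave and the support strictly convex. Finally, nondegenerate initial pressures of class $C^{1,\beta}$ with $\beta>1/2$ are regularised instantly.

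\medskip\noindent\textbf{2020 MSC} Primary: 35R35. Secondary: 35Q84; 35K65; 35H10; 35B65.

\noindent\textbf{Keywords} Kinetic porous medium equation $\cdot$ Free boundary $\cdot$ Improvement of flatness
\end{abstract}

\section{Introduction and main results}\label{Sec:Intro}

Given $m>1$ and a smooth force field $F(t,x,v)$, we study nonnegative solutions of
\begin{equation}\label{eq}
\T f+\nabla_v\cdot(F\,f)=\Delta_vf^m\,,\qquad\T:=\partial_t+v\cdot\nabla_x\,,
\end{equation}
where $z=(x,v)\in\R^d\times\R^d$. For $F=-v$, Brigati, Carlier, Dolbeault and Quattrocchi~\cite{BCDQ} interpreted~\eqref{eq} as a gradient flow of the free energy. With $\alpha:=1/(m-1)$, the \emph{pressure} $p:=\frac m{m-1}\,f^{m-1}$ formally solves
\[
\cN_F(p):=\T p+F\cdot\nabla_vp+\tfrac1\alpha\,p\,(\nabla_v\cdot F-\Delta_vp)-|\nabla_vp|^2=0
\]
in $\{p>0\}$. The boundary of this set is the \emph{free boundary}. Two degeneracies meet there: the diffusion does not act on $x$, and its coefficient vanishes with $p$. They are worst at the \emph{characteristic points}, where $\nabla_vp=0$, so that the diffusion is tangent to the free boundary. Every smooth compact support in $\R^{2d}$ has such points, for instance where $x_1$ is maximal.

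By a \emph{solution} in an open set, we mean a locally bounded function $f\ge0$ such that $\nabla_vf^m\in\mathrm L^2_{\rm loc}$ and, in the sense of distributions,
\begin{equation}\label{entropy}
\T S(f)+\nabla_v\cdot\big(F\,S(f)\big)+\big(f\,S'(f)-S(f)\big)\,\nabla_v\cdot F-\Delta_vS_m(f)\le-\,m\,f^{m-1}\,S''(f)\,|\nabla_vf|^2
\end{equation}
for every convex $S\in C^2$ such that $S''$ has compact support in $(0,\infty)$. Here $S_m'(s)=m\,s^{m-1}S'(s)$, and the choices $S(s)=\pm s$ give~\eqref{eq}. These are the usual entropy conditions of~\cite{Car,CK}. They pass to strong limits of nondegenerate approximations such as those of~\cite{BDM}. They follow from~\eqref{eq} if $f$ is continuous, or if $\nabla_vf\in\mathrm L^2_{\rm loc}$, which covers the bounded gradient flows of~\cite{BCDQ} for $m\le3/2$. A solution of the Cauchy problem is moreover required to belong to $\mathrm L^\infty_{\rm loc}([0,\infty);\mathrm L^1\cap\mathrm L^\infty)$ and to attain its initial datum in~$\mathrm L^1$.

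A point of $\spt f$ is \emph{regular} if, in a neighbourhood, $p=\tilde p_+$ a.e.\ for a $C^\infty$ function $\tilde p$ such that $\tilde p+|\nabla_z\tilde p|>0$ at that point. Near a regular point the free boundary is thus a smooth hypersurface, or is empty. On $\spt f$, derivatives of $p$ are understood as those of $\tilde p$. We write
\[
p\approx_\eps P\quad\text{if}\quad(P-\eps)_+\le p\le(P+\eps)_+\quad\text{a.e.},
\]
and set $Q_r:=(-r,r)\times B_r\times B_r$. The solutions of $\cN_0(\rho)=0$ which are affine in $z$ are the \emph{planar fronts}
\begin{equation}\label{front}
\rho(t,x,v)=c+\xi\cdot x+b(t)\cdot v+\int_0^t|b(s)|^2\,ds\,,\qquad b(t):=\eta-t\,\xi\,,
\end{equation}
with parameters $(c,\xi,\eta)\in\R\times\R^d\times\R^d$. For $\xi=0$ these are the travelling waves of the porous medium equation. The front $x_1-t\,v_1+t^3/3$ is the model of a characteristic point.

\begin{theorem}[Flatness implies smoothness]\label{thm1}
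Let $d\ge1$, $m>1$ and $\Lambda\ge1$. There are $\eps_0>0$ and $N_0\in\N$ with the following property. Let $f$ solve~\eqref{eq} in $Q_1$ with $F\in C^\infty(\overline{Q_1})$, and let $\rho$ be a planar front with $\Lambda^{-1}\le|c|+|\xi|+|\eta|\le\Lambda$. If
\[
p\approx_{\eps_0}\rho\quad\text{in }Q_1\quad\text{and}\quad\|F\|_{C^{N_0}(Q_1)}\le\eps_0\,,
\]
then every point of $\spt f\cap Q_{1/2}$ is regular. On this set, $p+|\nabla_zp|\ge1/C_0$ and $|D^lp|\le C_l$ for all $l\in\N$, where $C_l$ depends only on $l$, $d$, $m$, $\Lambda$ and bounds on finitely many derivatives of $F$.
\end{theorem}

\noindent Nothing is assumed on the gradient of $p$, on the shape of its support, or on the direction of the front. After a change of frame, every smooth force is small at small scales, and the hypotheses hold at a small scale around each regular point (see the proof of Corollary~\ref{cor:stab}). Flatness therefore characterises regular points.

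Our main application concerns the Cauchy problem with friction $\gamma>0$ and potential $V$:
\begin{equation}\label{well}
F=-\,\gamma\,v-\nabla V(x)\,,\qquad H:=\tfrac12\,|v|^2+V(x)\,.
\end{equation}
We assume that either $x\in\mathbb T^d$ and $V=0$, or $x\in\R^d$ and $V$ is smooth, tends to $+\infty$ at infinity, and has a single critical point, where $V=0$. The functions $\gamma\,(h-H)_+$ are stationary pressures.

\begin{theorem}[Eventual smoothness and concavity]\label{thm2}
Let $d\ge1$ and $m>1$. Let $f$ solve the Cauchy problem for~\eqref{eq}-\eqref{well} with a bounded, compactly supported datum $f_0\not\equiv0$. Let $P_*=\gamma\,(h_*-H)$ be such that $(P_*)_+$ is the pressure of the stationary state with the mass of $f_0$. There is $T>0$ such that every point of $\spt f\cap\{t>T\}$ is regular, and
\[
\lim_{t\to\infty}\ \sup_{\spt f(t)}\big|D^l(p-P_*)\big|=0\quad\forall\,l\in\N\,.
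\]
The boundary of $\spt f(t)$ converges to $\{H=h_*\}$ in $C^\infty$. If $D^2V>0$, then for large $t$ the support of $f(t)$ is a strictly convex body, on which $p(t)$ is uniformly concave.
\end{theorem}

\noindent Without force, Brigati, Carlier and Dolbeault~\cite{BCD} found a fundamental solution supported in an ellipsoid when $1<m<1+1/d$. In this range, $A:=\frac{1+d-d\,m}{3-d+d\,m}$ is positive, and their change of variables
\[
f(t,x,v)=R^{-d\,(1+A)}\,g\Big(\log R,\frac xR,\frac v{R^A}-\frac xR\Big)\,,\qquad R=\big(1+(1-A)\,t\big)^{\frac1{1-A}}\,,
\]
leads to~\eqref{well} with $\gamma=1+A$ and $V=A\,|x|^2/2$. It is affine in $z$. It also preserves~\eqref{entropy}, which extends by linearity and density to entropies depending smoothly on $t$. Theorem~\ref{thm2} then has the following consequence.

\begin{corollary}\label{cor:free}
Let $F=0$ and $1<m<1+1/d$. After a finite time, every solution with a bounded, compactly supported datum $f_0\not\equiv0$ has a smooth, strictly convex support, on which the pressure is smooth and concave. In self-similar variables, the pressure and the free boundary converge in $C^\infty$ to those of the fundamental solution with the same mass.
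\end{corollary}

The second application is for small times. It covers the equation of~\cite{BCDQ} in the whole space.

\begin{theorem}[Instantaneous regularisation]\label{thm3}
Let $d\ge1$, $m>1$, and assume that $\nabla_zF$ and its derivatives are bounded on $[0,1]\times\R^{2d}$. Let $f$ solve the Cauchy problem with initial pressure $(P_0)_+$, where $P_0\in C^{1,\beta}(\R^{2d})$ with $\beta\in(1/2,1]$, the set $\{P_0\ge0\}$ is compact, and $\nabla_zP_0\neq0$ on $\{P_0=0\}$. Then there is $T>0$ such that every point of $\spt f\cap\{0<t<T\}$ is regular.
\end{theorem}

Three ingredients enter the proof of Theorem~\ref{thm1}. First, we use two scaling parameters and adjust their ratio to the current front at each step of an iteration. Interior, noncharacteristic and characteristic points are then handled together. Second, the equation linearised at a planar front is hypoelliptic up to the boundary, uniformly in the direction of the front, because $\nabla_v\rho$ cannot remain small for long. Third, solutions of this linear equation provide barriers for~\eqref{eq}, so that the free boundary never has to be straightened.

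We make no claim about points that are flat at no scale, nor about rates of convergence. Theorem~\ref{thm2} does not cover $F=-v$ in the whole space, where the mass spreads out at a diffusive scale.

\medskip We now compare these results with earlier work. For the porous medium equation, the free boundary of a compactly supported solution was shown to be eventually Lipschitz in~\cite{CVW}, then $C^{1,\beta}$ in~\cite{CW} and $C^\infty$ in~\cite{Koch}, under a nondegeneracy assumption on the data. Smoothness for small times is due to~\cite{DH,Koch} and eventual concavity to~\cite{LV}. The closest predecessor of our results is the work of Kienzler, Koch and V\'azquez~\cite{KKV}, who proved that flatness implies smoothness and removed that assumption; see also~\cite{LWZ}. For solutions independent of $x$ and $F=0$, Theorem~\ref{thm1} is essentially their theorem. The classical theory uses a hodograph transform in a direction of diffusion, which does not exist at a characteristic point.

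For~\eqref{eq}, existence is studied in~\cite{BCD,BCDQ,BDM,HWZ} and convergence in $\mathrm L^1$ in~\cite{BCD,CKS}. A regularity theory is described in~\cite{BCD} as still missing, and we know of no earlier result on the smoothness of its free boundary. The free boundaries of the obstacle problem for Kolmogorov's operator, studied in~\cite{Bow,Nys}, involve a diffusion that does not vanish. At the grazing set of a fixed wall, kinetic equations lose regularity~\cite{KW}, whereas no loss occurs at the characteristic points considered here. The general scheme of improvement of flatness by linearisation is taken from~\cite{Sav,DS}, and its use with polynomials of high degree from~\cite{DSS}. The Riccati formula of Section~\ref{Sec:Linear} comes from the theory of affine processes~\cite{DFS}, and the corrector $v\cdot\nabla V$ of Section~\ref{Sec:Global} is standard in hypocoercivity~\cite{Vil}.

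\medskip Section~\ref{Sec:Prelim} contains the invariances and the comparison principle, and Section~\ref{Sec:Linear} the linear theory. We prove Theorem~\ref{thm1} in Section~\ref{Sec:Flat}, and Theorems~\ref{thm2} and~\ref{thm3} in Section~\ref{Sec:Global}.

\section{Invariances and comparison}\label{Sec:Prelim}

\noindent\textbf{Step 1: Changes of frame and of scale.} If $X$ is a smooth curve, then $p(t_0+t,X(t)+x,X'(t)+v)$ is the pressure of a solution for the force $F(t_0+t,X+x,X'+v)-X''$. When $(X,X')$ is the characteristic of $F$ issued from $Z_0=(t_0,z_0)$, the new force vanishes on $\{z=0\}$. We call this \emph{centring at $Z_0$}. If $X$ is instead the straight line issued from $Z_0$, the front~\eqref{front} becomes the front with parameters $(\rho(Z_0),\xi,b(t_0))$.

For $r$, $\lambda>0$, the \emph{rescaling}
\[
p^{r,\lambda}:=r\,\lambda^{-2}\,p(r\,t,r\,\lambda\,x,\lambda\,v)\,,\qquad F^{r,\lambda}:=r\,\lambda^{-1}\,F(r\,t,r\,\lambda\,x,\lambda\,v)
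\]
also preserves solutions, and it multiplies $\cN_F(P)$ by $r^2\lambda^{-2}$. It turns the parameters of a front into $(r\lambda^{-2}c,\,r^2\lambda^{-1}\xi,\,r\lambda^{-1}\eta)$. The \emph{size} of a front, or of its initial value, is $|c|+|\xi|^2+|\eta|^2$, and a front of size $1$ is called \emph{normalised}. Given $r\le1$, the rescaled front is normalised for
\begin{equation}\label{lambda}
\lambda^2=r\,|c|+r^2\,|\eta|^2+r^4\,|\xi|^2\,,
\end{equation}
which lies between $r^4$ and $r$ times the size. For $r$, $\lambda\le1$, two facts will be used.
\begin{itemize}
\item[(R1)] A monomial of degree $i$ in $x$ and $j$ in $v$ is multiplied by $r^{1+i}\,\lambda^{i+j-2}$. This factor is at most $r$ if $i+j\ge2$.
\item[(R2)] Let $[F]_N:=\|\nabla_zF\|_{C^N(Q_1)}$. Then $[F^{r,\lambda}]_N\le r\,[F]_N$, and $\|F\|_{C^N(Q_1)}\le C\,[F]_N$ if $F(t,0)=0$.
\end{itemize}

\step{Step 2: Comparison with smooth barriers.}

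\begin{lemma}\label{lem:kato}
Let $f$ be a solution, $\Phi$ a smooth function, and $g$ the density with pressure $\Phi_+$. If $\cN_F(\Phi)\ge0$ in $\{\Phi>0\}$, then
\begin{equation}\label{kato}
\T(f-g)_++\nabla_v\cdot\big(F\,(f-g)_+\big)-\Delta_v(f^m-g^m)_+\le0\,.
\end{equation}
If $\cN_F(\Phi)\le0$ in $\{\Phi>0\}$, the same holds with $f$ and $g$ exchanged.
\end{lemma}

\begin{proof}
Let $\cR(g):=\T g+\nabla_v\cdot(F\,g)-\Delta_vg^m$. We argue locally, and first take any smooth $g>k$, where $k>0$ is a constant. Letting $S(s)$ tend to $(s-k)_+$ in~\eqref{entropy}, we find that $\hat f:=\max(f,k)$ satisfies $\cR(\hat f)\le k\,\one_{f\le k}\,\nabla_v\cdot F$. The function $u:=\hat f-g$ has $\nabla_vu\in\mathrm L^2_{\rm loc}$, and
\[
\T u\le\nabla_v\cdot J-\cR(g)+k\,\one_{f\le k}\,\nabla_v\cdot F\,,\qquad J:=\nabla_v(\hat f^m-g^m)-F\,u=m\,\hat f^{m-1}\,\nabla_vu+O(|u|)\,.
\]
Let $\varphi$ be a smooth convex approximation of the positive part which vanishes on $(-\infty,0]$. The Galilean convolution used in~\cite[Section~2]{BCDQ} commutes with $\T$ and $\nabla_v$, which justifies the chain rule
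\[
\T\varphi(u)\le\nabla_v\cdot\big(\varphi'(u)\,J\big)-\varphi''(u)\,\nabla_vu\cdot J-\varphi'(u)\,\cR(g)\,.
\]
The middle term is at most $C\,\varphi''(u)\,|u|\,|\nabla_vu|$, which tends to $0$ in $\mathrm L^1_{\rm loc}$. Hence~\eqref{kato} holds with right-hand side $-\one_{f>g}\,\cR(g)$. Since $(g-f)_+=(f-g)_+-(f-g)$, the exchanged inequality holds with right-hand side $\one_{f\le g}\,\cR(g)$.

Now let $\vartheta$ be smooth and nondecreasing, with $\vartheta=1$ on $(-\infty,0]$ and $\vartheta(s)=s$ for $s\ge2$. Let $g_\delta$ have pressure $\Phi_\delta:=\delta\,\vartheta(\Phi/\delta)$. Then $\cR(g_\delta)$ is a positive constant times $\Phi_\delta^{\alpha-1}\,\cN_F(\Phi_\delta)$, and
\[
\cN_F(\Phi_\delta)=\vartheta'(\Phi/\delta)\,\cN_F(\Phi)+O(\delta)\,\one_{\Phi<2\delta}+O\big(|\nabla_v\Phi|^2\big)\,\one_{0<\Phi<2\delta}\,.
\]
For a cut-off $\chi$, we have $\int\chi\,|\nabla_v\Phi|^2\,\one_{0<\Phi<2\delta}=-\int\min(\Phi_+,2\delta)\,\nabla_v\cdot(\chi\nabla_v\Phi)=O(\delta)$. So $\cR(g_\delta)$ has the required sign up to $O(\delta^\alpha)$ in $\mathrm L^1_{\rm loc}$, and we let $\delta\to0$.
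\end{proof}

We call such functions $\Phi$ \emph{upper} and \emph{lower barriers}. Integrating~\eqref{kato} in $z$ gives the comparison principle in two forms.
\begin{itemize}
\item[(C1)] Let $\Phi$ be an upper barrier in a bounded open set $D\subset\{t<t_2\}$. If $p\le\Phi_+$ in $D$ near $\partial D\cap\{t<t_2\}$, then $p\le\Phi_+$ in $D$. The same holds for lower barriers, with reversed inequalities.
\item[(C2)] In the Cauchy problems of Theorems~\ref{thm2} and~\ref{thm3}, an upper barrier that lies above $p$ initially stays above it. A lower barrier with compactly supported positive part that lies below $p$ initially stays below it.
\end{itemize}
For (C2), one uses the cut-offs $\chi(H/R)$ or $\chi(|z|/R)$, respectively. Their images under $v\cdot\nabla_x+F\cdot\nabla_v$ and $\Delta_v$ are bounded and tend pointwise to $0$ as $R\to\infty$, and $f\in\mathrm L^1\cap\mathrm L^m$.

\section{The equation linearised at a planar front}\label{Sec:Linear}

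In this section $\rho$ is a normalised front with $c\ge0$, and $n:=(\xi,\eta)$. Constants do not depend on $\rho$. We fix $n_0>0$ such that $\rho\ge1/2$ in $\overline{Q_1}$ whenever $|n|<n_0$. The linearisation of $\cN_0$ at $\rho$ is
\[
L:=\T-\tfrac1\alpha\,\rho\,\Delta_v-2\,b(t)\cdot\nabla_v\,.
\]

\begin{proposition}\label{prop:lin}
Let $t_1\in[-1,0)$. There is a linear map which sends $W_0\in C_c^\infty(B_1\times B_1)$ to a smooth function $W$ on $\overline{Q_1}\cap\{t\ge t_1\}$, such that $LW=0$, $W(t_1)=W_0$ and $|W|\le\|W_0\|_\infty$ wherever $\rho\ge0$. Moreover, for all $k\in\N$ and some integers $M_k\ge1$:
\begin{itemize}
\item[\rm(i)] $\|W\|_{C^k}\le C_k\,\|W_0\|_{C^{4k+2d+1}}$;
\item[\rm(ii)] $|D^iW|\le C_k\,(t-t_1)^{-M_k}\,\|W_0\|_\infty$ for $i\le k$;
\item[\rm(iii)] if $\delta\le1/2$ and $W_0=0$ on $\{\rho(t_1,\cdot)\ge\delta\}$, then $|W|\le C\,\big(\delta/(t-t_1)^3\big)^\alpha\,\|W_0\|_\infty$.
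\end{itemize}
\end{proposition}

\noindent The proof takes up the rest of the section.

\step{Step 1: Smooth solutions in a half-space.} The vector field $\T-b\cdot\nabla_v$ annihilates $\rho$. We follow its flow, by setting
\[
v=u-\int_0^tb(s)\,ds\,,\qquad x=y+t\,u-\int_0^t(t-s)\,b(s)\,ds\,,
\]
and in this section we write $z=(y,u)$. Then $\rho=c+n\cdot z$, the set $\HH:=\{\rho\ge0\}$ does not depend on time, and
\[
L=\partial_t-\tfrac1\alpha\,\rho\,Y\cdot Y-b\cdot Y\,,\qquad Y:=\nabla_u-t\,\nabla_y\,,\qquad Y\rho=b\,.
\]
For $\zeta=(\zeta_y,\zeta_u)\in\R^{2d}$, let $\omega(t):=\zeta_u-t\,\zeta_y$. The function $e_\zeta:=\exp(i\,\zeta\cdot z+\Psi_0(t)+\Psi(t)\,\rho)$ solves $Le_\zeta=0$ if
\[
\alpha\,\Psi'=(i\,\omega+\Psi\,b)\cdot(i\,\omega+\Psi\,b)\,,\qquad\Psi_0'=b\cdot(i\,\omega+\Psi\,b)\,.
\]
We take $\Psi(t_1)=\Psi_0(t_1)=0$. Since $\alpha\,\mathrm{Re}\,\Psi'\le|b|^2\,(\mathrm{Re}\,\Psi)^2$, we have $\mathrm{Re}\,\Psi\le0$, and then $\mathrm{Re}\,\Psi_0\le0$. Next,
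\[
\tfrac\alpha2\,\big(|\Psi|^2\big)'=\big(|b|^2\,|\Psi|^2-|\omega|^2\big)\,\mathrm{Re}\,\Psi\le|\omega|^2\,|\Psi|\,.
\]
So $\Psi$ exists on $[t_1,2]$, with $|\Psi|\le C\,|\zeta|^2$, and $|D_z^ke_\zeta|\le C_k\,(1+|\zeta|)^{2k}$ on $\HH$. The real part of $(2\pi)^{-2d}\int\widehat W_0(\zeta)\,e_\zeta\,d\zeta$ is therefore a smooth solution $W$ on $[t_1,2]\times\HH$ with datum $W_0$, and all its $z$-derivatives are bounded. The equation expresses a time derivative through two $z$-derivatives, which gives~(i) on bounded subsets of $\HH$.

\step{Step 2: A maximum principle that damps the boundary layer.} If $n\neq0$, let $\partial_\nu:=|n|^{-2}\,n\cdot\nabla_z$, so that $\partial_\nu\rho=1$. We write $Y=b\,\partial_\nu+Y'$, where $Y'$ is tangent to $\partial\HH$ and has coefficients depending only on $t$. For $j\in\N$, let
\[
L_j:=L-\tfrac j\alpha\,b\cdot(Y+Y')\,.
\]
Constant tangential derivatives commute with $L_j$. Since $Y\cdot Y=b\cdot(Y+Y')\,\partial_\nu+Y'\cdot Y'$, we have $\partial_\nu L_j=L_{j+1}\,\partial_\nu-\frac1\alpha\,Y'\cdot Y'$, and by induction
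\begin{equation}\label{commute}
L_j\,\partial_\nu^jW=\tfrac j\alpha\,Y'\cdot Y'\,\partial_\nu^{j-1}W\,.
\end{equation}

On $\partial\HH$, the operator $L_j$ reduces to $\partial_t-(1+\frac j\alpha)\,|b|^2\,\partial_\nu$ plus a tangential first-order term. Hence $L_jU\ge0$ at any maximum of $U$ over $(t',t]\times\HH$, even if it lies on $\partial\HH$. As $e^{Ct}(1+|z|^2)$ is a strict supersolution, the maximum principle holds for bounded smooth functions on $\HH$, without boundary condition. In particular $|W|\le\|W_0\|_\infty$, and this also holds if $n=0$.

Assume that $|n|\ge n_0$, and let $t_1\le t'<t\le1$ and $s:=t-t'$. We have
\[
B(t):=\int_{t'}^t|b|^2=s\,\big|b\big(\tfrac{t+t'}2\big)\big|^2+\tfrac1{12}\,s^3\,|\xi|^2\ge s^3/C\,.
\]
For $\delta>0$, a direct computation shows that
\[
\phi:=\Big(\frac\delta{\delta+B/\alpha}\Big)^\alpha\exp\Big(-\frac\rho{\delta+B/\alpha}\Big)
\]
solves $L\phi=0$. Since $Y'\phi=0$ and $\partial_\nu\phi\le0$, we have $L_j\phi\ge0$. Also, $\phi(t')\ge1/e$ on $\{\rho\le\delta\}$. With $\|\cdot\|$ denoting the supremum over $\HH$, the maximum principle yields
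\begin{equation}\label{layer}
\|U(t)\|\le\sup_{\rho\ge\delta}|U(t')|+C\,\big(\delta/s^3\big)^\alpha\,\|U(t')\|+s\,\sup_{[t',t]}\|L_jU\|
\end{equation}
for every bounded smooth $U$. Taking $j=0$ and $t'=t_1$ proves~(iii) on $\HH$. If $|n|<n_0$, the hypothesis of~(iii) forces $W_0=0$.

\step{Step 3: Estimates of the derivatives.} Let $\|W_0\|_\infty=1$. We claim that, for $\delta\le1$ and $t\le1$,
\begin{equation}\label{interior}
\sup_{\rho\ge\delta}|D_z^kW(t)|\le C_k\,\min(\delta,t-t_1)^{-2k}\,.
\end{equation}
Consider a point where $\rho=\rho_0\ge\delta$. In the original variables, move it to the origin by a Galilean translation, and rescale with $r=a\,\min(\delta,t-t_1)$ and $\lambda=\sqrt{r\,\rho_0}\ge r$, where $a$ is a small constant. The new front has $c=1$ and $|n|\le C\sqrt a$, so it takes values in $[1/2,2]$ in $Q_1$. The corresponding operators $L$ have uniformly smooth coefficients and satisfy H\"ormander's bracket condition uniformly. By the hypoelliptic estimates of~\cite{Hor}, each derivative at the origin of a solution is bounded by a constant times its supremum over $Q_1$. Scaling back gives~\eqref{interior}. If $|n|<n_0$, this is enough for~(ii).

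Let $|n|\ge n_0$. We prove by induction on $j$ that, for every tangential derivative $D'$ of any order, $U:=\partial_\nu^jD'W$ satisfies $\|U(t)\|\le C\,(t-t_1)^{-M}$ for some $C$ and $M$. Let $\mathsf u(s):=\|U(t_1+s)\|$, which is bounded by Step~1. Apply~\eqref{layer} between $t_1+s/2$ and $t_1+s$, with $\delta=a\,s^3$. The first term on the right is controlled by~\eqref{interior}. The last one is controlled by~\eqref{commute} and the induction hypothesis, and vanishes if $j=0$. Thus
\[
\mathsf u(s)\le C\,a^\alpha\,\mathsf u(s/2)+C(a)\,s^{-M}\,,
\]
where $M$ does not depend on $a$. Choosing $C\,a^\alpha\le2^{-M-1}$, we get $\sup_ss^M\,\mathsf u(s)\le2\,C(a)$. Using the equation for time derivatives, we obtain~(ii) on bounded subsets of $\HH$.

It remains to define $W$ where $\rho<0$, which is needed only if $|n|\ge n_0$. At each time, we apply Seeley's extension operator~\cite{See} in the direction $n$. It is linear, bounded in $C^k$ for every $k\ge0$, commutes with $\partial_t$, and uses only values within a bounded distance. It therefore preserves (i), (ii) and (iii). \qed

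\section{Flatness implies smoothness}\label{Sec:Flat}

We use the H\"older estimate of~\cite{GIMV} in the following form. Let $u$ be a bounded weak solution, with $\nabla_vu\in\mathrm L^2_{\rm loc}$, of
\begin{equation}\label{gimv}
\T u=\nabla_v\cdot(a\,\nabla_vu)+B\cdot\nabla_vu+G\,,
\end{equation}
where $a$, $1/a$, $B$ and $G$ are bounded and measurable, and $a>0$. Then $u$ is locally H\"older continuous, with bounds depending only on those of $u$, $a$, $1/a$, $B$ and $G$.

\step{Step 1: Approximation by a solution of the linear equation.}

\begin{lemma}\label{lem:approx}
Let $J\ge1$ be an integer and $\tau$, $\sigma\in(0,1/8)$. There is $\eps_*>0$ with the following property. Let $\rho$ be a normalised front with $c\ge0$, $f$ a solution and $P$ a smooth function such that, in $Q_1$,
\[
p\approx_\eps P\,,\qquad|\cN_F(P)|\le\sigma\,\eps\,,\qquad\|P-\rho\|_{C^2}+\|F\|_{C^1}+\eps\le\eps_*\,.
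\]
Then there is a smooth function $W$ on $Q_\tau$ such that $LW=0$ where $\rho\ge0$, $\|W\|_{C^k(Q_\tau)}\le C_k\,\tau^{-M_k}$ for all $k$, and
\[
p\approx_{\eps'}P+\eps\,W\quad\text{in }Q_\tau\,,\qquad\eps':=C_J\,(\tau^J+\sigma)\,\eps\,.
\]
The constants $C_k$, $M_k$ and $C_J$ do not depend on $\tau$ and $\sigma$.
\end{lemma}

\begin{proof}
Let $t_1:=-2\,\tau$, and define $\delta$ by $(\delta/\tau^3)^\alpha=\sigma$. We write $o(1)$ for quantities that tend to $0$ with $\eps_*$, uniformly in the data, when $J$, $\tau$ and $\sigma$ are fixed.

\emph{Interior continuity.} In $\{\rho>\delta/4\}\cap Q_1$, both $p$ and $P$ exceed $\delta/8$. Let $g$ be the density with pressure $P$ there. The function $u:=(f-g)/\eps$ is bounded in terms of $\delta$ and solves
\[
\T u+\nabla_v\cdot(F\,u)=\Delta_v\big[\Theta(t,z,u)\big]-\cR(g)/\eps\,,\qquad\Theta(t,z,s):=\big((g+\eps\,s)^m-g^m\big)/\eps\,.
\]
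The derivatives of $\Theta$ in $(v,s)$ up to order two are bounded in terms of $\delta$, and $\partial_s\Theta=m\,f^{m-1}$ at $s=u$. By the chain rule, this equation has the form~\eqref{gimv}. Consequently $w:=(p-P)/\eps$, which satisfies $|w|\le1$, has a modulus of continuity on $\{\rho\ge\delta/2\}\cap Q_{9/10}$ that depends only on $\delta$. By mollification, we find a smooth function $\bar w(z)$ with $|\bar w|\le1$, whose derivatives are bounded in terms of $\tau$ and $\sigma$, and such that
\[
|\bar w-w(t_1,\cdot)|\le\sigma/2\quad\text{on}\quad\{\rho(t_1,\cdot)\ge\delta,\ |z|\le1/2\}\,.
\]

\emph{Barriers.} Let $\chi\in C_c^\infty(B_1\times B_1)$ equal $1$ near $\{|z|\le1/2\}$. Let $\psi$ be a smooth function of $\rho(t_1,z)/\delta$, equal to $1$ where $\rho\le\delta$ and to $0$ where $\rho\ge2\,\delta$. Both take values in $[0,1]$. Let $W^\pm$ be given by Proposition~\ref{prop:lin} with data
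\[
W_0^\pm:=\chi\,\big((1-\psi)\,\bar w\pm\psi\big)\,.
\]
By~(i), the $C^3$ norms of $W^\pm$ are bounded in terms of $\tau$ and $\sigma$. By~(iii), applied with $2\,\delta$, we have $|W^+-W^-|\le C\,\sigma$ in $Q_\tau$. Define
\[
E:=3\cdot4^J\,\big(|z|^2+A\,(t-t_1)\big)^J+\sigma+2\,\sigma\,(t-t_1)\,,\qquad\Phi^\pm:=P+\eps\,(W^\pm\pm E)
\]
in $D:=\{t_1<t<\tau,\ |z|<1/2\}$. With $h:=|z|^2+A\,(t-t_1)$, we have $|\nabla_vh|^2\le4\,h$, and therefore $L(h^J)\ge J\,h^{J-1}\,(A-C\,J)$. Taking $A=C\,J$, we obtain $LE\ge2\,\sigma$.

The functions $P\pm\eps$ and $\Phi^\pm$ differ from $\rho$ by $o(1)$. Outside a set $\{\rho\ge-o(1)\}$ they are all negative and $p=0$, so there is nothing to check. A point of this set is within distance $o(1)$ of $\{\rho\ge0\}$, since $|n|\ge n_0$ if $\rho$ takes negative values in $Q_1$. On this set we thus have $LW^\pm=o(1)$, $|W^\pm|\le1+o(1)$ and $W^\pm(t_1)=W_0^\pm+o(1)$. Expanding $\cN_F$, we find there
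\[
\pm\,\cN_F(\Phi^\pm)=\pm\,\cN_F(P)+\eps\,\big(LE+o(1)\big)\ge\eps\,\big(\sigma-o(1)\big)\ge0\,.
\]
Hence $\Phi^+$ is an upper barrier and $\Phi^-$ a lower barrier in $D$.

\emph{Boundary values.} On $\{|z|=1/2\}$ we have $E\ge3$. On $\{t=t_1,\ \rho\le\delta\}$ we have $W_0^\pm=\pm1$ and $E\ge\sigma$. In both cases $\Phi^+>P+\eps$ and $\Phi^-<P-\eps$. On $\{t=t_1,\ \rho\ge\delta\}$ we have $W_0^-\le\bar w\le W_0^+$, so that $\Phi^-<p<\Phi^+$, and $p$ is continuous near this set. These strict inequalities persist in a neighbourhood. By~(C1), $(\Phi^-)_+\le p\le(\Phi^+)_+$ in $D$. Since $E\le C_J\,(\tau^J+\sigma)$ in $Q_\tau$, the function $W:=W^+$ has the required properties, by~(ii).
\end{proof}

\step{Step 2: Improvement of flatness at any order.} Let $k\ge3$, and let $q(z)$ be a polynomial of degree at most $2k$. We denote by $q^\flat$ its affine part and by $|q|$ the sum of the absolute values of its coefficients. There is a unique function
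\[
\sP[q,F]=q(z)+\sum_{i=1}^kt^i\,P_i(z)\quad\text{such that}\quad\cN_F\big(\sP[q,F]\big)=O(t^k)\,.
\]
Indeed, the $P_i$ are determined recursively, as polynomials in $z$, in the coefficients of $q$, and in the derivatives of $F$ at $t=0$. For some $N=N(k)$, both $\sP[q,F]$ and $\cN_F(\sP[q,F])$ are therefore continuous polynomial functions of $q$ and $F\in C^N(\overline{Q_1})$, with values in $C^{k+1}(\overline{Q_1})$. By uniqueness, $\sP$ commutes with rescalings, and $\sP[q^\flat,0]$ is the front with initial value $q^\flat$.

Fix an integer $K\ge1$ and take $k:=2K+10$. Given $\theta$, $\kappa\in(0,1/4)$, set $\sigma:=\theta^{K+4}$. We say that $(p,F,q,\eps)$ is \emph{admissible} if $p$ is the pressure of a solution in $Q_1$ with force $F$, and:
\begin{itemize}
\item[(a)] $0\in\spt p$, $F(t,0)=0$, and $q^\flat$ has size $1$, with $q(0)\ge0$;
\item[(b)] $|q-q^\flat|\le\kappa$, $[F]_N\le\kappa$ and $\eps\le\kappa^2$;
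\item[(c)] $P:=\sP[q,F]$ satisfies $p\approx_\eps P$ and $|\partial_t^k\,\cN_F(P)|\le\sigma\,\eps$ in $Q_1$.
\end{itemize}

\begin{lemma}\label{lem:improve}
There are $\theta$, $\kappa$ and $C$, depending only on $d$, $m$ and $K$, with the following property. If $(p,F,q,\eps)$ is admissible, there are a polynomial $q'$ with $|q'-q|\le C\,\eps/\theta$ and a number $\lambda\in[\theta^2/2,2\sqrt\theta]$ such that $\big(p^{\theta,\lambda},F^{\theta,\lambda},(q')^{\theta,\lambda},\theta^K\eps\big)$ is admissible.
\end{lemma}

\begin{proof}
Below, $C$ does not depend on $\theta$ or $\kappa$. We take $\theta$ small, and then $\kappa$ small in terms of $\theta$. Let
\[
M:=M_{2k}\,,\qquad\tau:=\theta^{1/(M+2)}\,,\qquad J:=(M+2)(K+4)\,,
\]
so that $\tau^J=\sigma$, $\tau^{-M}\le1/\theta$ and $2\sqrt\theta\le\tau$. Let $\rho:=\sP[q^\flat,0]$. We have $\|P-\rho\|_{C^2}\le C\,\kappa$, and $|\cN_F(P)|\le\sigma\,\eps$ by Taylor's formula in $t$. Lemma~\ref{lem:approx} gives $W$ such that $\|W\|_{C^{2k}(Q_\tau)}\le C/\theta$ and $p\approx_{C\sigma\eps}P+\eps\,W$ in $Q_\tau$.

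Let $q_W$ be the Taylor polynomial of degree $2k$ of $W(0,\cdot)$ at $z=0$. Let $\Omega$ be the derivative of $\sP[\cdot,0]$ at $q^\flat$ in the direction $q_W$, so that $\Omega(0,\cdot)=q_W$ and $L\Omega=O(t^k)$. Since the origin is in the closure of $\{\rho>0\}$, $LW$ vanishes there to infinite order. A time derivative costs at most two $z$-derivatives, so by induction on $i\le k$,
\[
\partial_t^i\,D_z^j\,(W-\Omega)(0)=0\quad\text{whenever }2\,i+j\le2\,k\,.
\]
Hence $|W-\Omega|\le C\,\theta^{-1}\,\theta^{(k+1)/2}\le C\,\sigma$ in $Q_{2\sqrt\theta}$. On the other hand,
\[
\big|\sP[q+\eps\,q_W,F]-P-\eps\,\Omega\big|\le C\,\kappa\,\theta^{-2}\,\eps\le\sigma\,\eps\,.
\]
It follows that $p\approx_{\eps'}\sP[q+\eps\,q_W,F]$ in $Q_{2\sqrt\theta}$, with $\eps'=C\,\sigma\,\eps$. Set $q':=q+\eps\,q_W+\eps'$ and $P':=\sP[q',F]$. Then $q'(0)\ge0$ because $0\in\spt p$, and
\[
|q'-q|\le C\,\eps/\theta\,,\qquad p\approx_{C\sigma\eps}P'\ \text{ in }Q_{2\sqrt\theta}\,,\qquad|\partial_t^k\,\cN_F(P')|\le C\,\eps/\theta\ \text{ in }Q_1\,.
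\]

The size of $(q')^\flat$ is in $[1/2,2]$. We choose $\lambda$ by~\eqref{lambda} with $r=\theta$. It lies in the stated range, and the rescaling maps $Q_1$ into $Q_{2\sqrt\theta}$. After rescaling, (a) holds. The flatness is at most $\theta\,\lambda^{-2}\,C\,\sigma\,\eps\le C\,\theta^{K+1}\,\eps$, and the bound on the residual is at most $\theta^{k+2}\,\lambda^{-2}\,C\,\eps/\theta\le C\,\theta^3\,\sigma\,\theta^K\eps$. This gives~(c) for small $\theta$. By (R1), the nonaffine part of the new polynomial has norm at most
\begin{equation}\label{nonaffine}
\theta\,|q-q^\flat|+C\,\eps\le\theta\,\kappa+C\,\kappa^2\le\kappa\,.
\end{equation}
Together with (R2), this gives~(b).
\end{proof}

\step{Step 3: Pointwise expansions.}

\begin{lemma}\label{lem:exp}
For each $l\ge1$, there are $\eps_l>0$, $N_l\in\N$ and $C$ with the following property. Assume that $0\in\spt p$, $F(t,0)=0$, $[F]_{N_l}\le\eps\le\eps_l$, and $p\approx_\eps\rho$ in $Q_1$ for a normalised front with $c\ge0$. Then there is a polynomial $\Pi(t,z)$ of degree at most $l$ such that
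\begin{equation}\label{expansion}
p\approx_{C\,s^{l+1}}\Pi\quad\text{in }Q_s\quad\forall\,s\le1\,,
\end{equation}
and $|D^i(\Pi-\rho)(0)|\le C\,\eps$ for $i\le l$.
\end{lemma}

\begin{proof}
Take $K=4\,l+6$ in Step~2 and $N_l=N(k)$. For $q=\rho(0,\cdot)$, both $\sP[q,F]-\rho$ and $\cN_F(\sP[q,F])$ are $O(\eps)$ in $C^{k+1}$. So $(p,F,q,C\,\eps/\sigma)$ is admissible if $\eps_l$ is small, and we can iterate Lemma~\ref{lem:improve}. After $j$ steps, the total rescaling has $r=\theta^j$ and $\lambda\le1$, with $r\,\lambda\ge\theta^{4j}$ and $\lambda^2/r\le\theta^{-j}$. Let $P^{(j)}$ be the $j$-th approximation, written in the original variables. In $Q_{\theta^{4j}}$, we have
\[
p\approx_{C\eps\,\theta^{(4l+5)j}}P^{(j)}\,,\qquad\big|D^i\big(P^{(j+1)}-P^{(j)}\big)\big|\le C\,\eps\,\theta^{j}\,\big(\theta^{4j}\big)^{l+1-i}\quad(i\le l+1)\,.
\]
Summing, we see that $P^{(j)}$ is bounded in $C^{l+1}(Q_{\theta^{4j}})$ uniformly in $j$. We also see that its Taylor polynomial of degree $l$ at $0$ converges to some $\Pi$, the error on the coefficients of order $i$ being $O\big(\eps\,\theta^{4j(l+1-i)}\big)$. Choosing $j$ with $\theta^{4(j+1)}<s\le\theta^{4j}$ gives~\eqref{expansion}. The case $j=0$ gives the bound on $\Pi-\rho$.
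\end{proof}

The hypotheses for $l=1$ already give expansions of all orders. Indeed, let $(p_j,F_j,q_j)$ be the iterates for $l=1$. By~\eqref{nonaffine} and (R2), $|q_j-q_j^\flat|+[F_j]_{N_1}\le C\,2^{-j}$. Hence $p_j\approx_{C2^{-j}}\rho_j$ for the normalised front $\rho_j:=\sP[q_j^\flat,0]$. Moreover $[F_j]_{N_l}\le\theta^j\,[F]_{N_l}$. For $j$ large, depending only on $l$ and $[F]_{N_l}$, Lemma~\ref{lem:exp} applies to $p_j$ at order $l$. Scaling back, we obtain~\eqref{expansion} for small $s$, with $C$ and the coefficients of $\Pi$ bounded in terms of $l$ and $[F]_{N_l}$.

\step{Step 4: Proof of Theorem~\ref{thm1}.} Let $N_0:=N_1+1$ and $Z=(t_0,z_0)\in\mathsf E:=\spt f\cap\overline{Q_{3/4}}$. Then $\rho(Z)\ge-\eps_0$. The characteristic issued from $Z$ stays within $C\,\eps_0$ of the straight line. After centring at $Z$, we therefore have $p\approx_{C\eps_0}\rho'$ in a fixed neighbourhood of the origin, where $\rho'$ is the front with parameters $(\rho(Z)_+,\xi,b(t_0))$. For small $\eps_0$, the size of $\rho'$ is bounded above and below in terms of $\Lambda$. After a rescaling with a small fixed $r$ and with $\lambda$ given by~\eqref{lambda}, Lemma~\ref{lem:exp} applies with $l=1$.

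Going back to the original variables, Step~3 provides polynomials $\Pi_Z^l$ of degree at most $l$, with bounded coefficients, such that
\begin{equation}\label{jets}
p\approx_{C_l\,s^{l+1}}\Pi_Z^l\quad\text{in }Z+Q_s\,,\qquad s\le s_l\,,
\end{equation}
uniformly in $Z\in\mathsf E$. Moreover $\Pi_Z^1(Z)\ge0$ and, for small $\eps_0$, $\Pi_Z^1(Z)+|\nabla_z\Pi_Z^1|\ge1/C_0$. By~\eqref{jets} with $l=1$, it follows that
\begin{equation}\label{ball}
\text{for small $s$, the set $Z+Q_s$ contains a ball of radius $s/C$ on which $p>0$ a.e.}
\end{equation}
On such a ball, $p\approx_\eps\Pi$ means $|p-\Pi|\le\eps$. By equivalence of norms on polynomials, $\Pi_Z^l$ is the Taylor polynomial of degree $l$ of $\Pi_Z^{l+1}$ at $Z$. For the same reason, with $s=|Z-Z'|$,
\[
\big|D^i\big(\Pi_Z^l-\Pi_{Z'}^l\big)(Z)\big|\le C_l\,|Z-Z'|^{l+1-i}\,,\qquad Z,\,Z'\in\mathsf E\,,\quad i\le l\,.
\]
These are the hypotheses of Whitney's extension theorem~\cite{Whi}. It gives $\tilde p\in C^\infty$ whose Taylor polynomials at every $Z\in\mathsf E$ are the $\Pi_Z^l$.

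By~\eqref{jets}, $\tilde p\ge0$ on $\mathsf E$, and $p=\tilde p$ at the Lebesgue points of $p$ in $\mathsf E$. If $\tilde p(Z)>0$, then $Z$ is interior to $\spt f$. So at a boundary point $Z\in Q_{3/4}$ of $\spt f$, we have $\tilde p=0$ and $\nabla_z\tilde p\neq0$. In a suitable neighbourhood of $Z$, the set $\{\tilde p>0\}$ is connected and contains no boundary point of $\spt f$. By~\eqref{ball} it meets $\spt f$, hence it is contained in $\spt f$. Thus $p=\tilde p_+$ near $Z$. The bounds in the theorem are those on the $\Pi_Z^l$. \qed

\medskip We shall use Theorem~\ref{thm1} in the following form.

\begin{corollary}[Stability of regular points]\label{cor:stab}
Let $F$ and $P$ be smooth near $Z_0$, with $\cN_F(P)=0$ in $\{P>0\}$, $P(Z_0)\ge0$ and $P(Z_0)+|\nabla_zP(Z_0)|>0$. Let $p_i$ be pressures of solutions such that $p_i\approx_{\eps_i}P$ in a fixed neighbourhood of $Z_0$, with $\eps_i\to0$. Then there is a neighbourhood $U$ of $Z_0$ such that, for large $i$, all points of $U\cap\spt p_i$ are regular. Moreover, $D^l(p_i-P)\to0$ uniformly on $U\cap\spt p_i$, for every $l$.
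\end{corollary}

\begin{proof}
Centre at $Z_0$, and let $q$ be the Taylor polynomial of degree $12$ of $P(0,\cdot)$. As $\cN_F(P)$ vanishes to infinite order at $0$, the induction used in Lemma~\ref{lem:improve}, with $k=6$, gives $P-\sP[q,F]=O(|(t,z)|^7)$. Rescale with a small $r$ and with the $\lambda$ which normalises $q^\flat$, so that $r^2/C\le\lambda\le C\sqrt r$. By (R1) and (R2), $\|F^{r,\lambda}\|_{C^{N_0}}=O(r)$, and $P^{r,\lambda}$ differs from a normalised front by $O(r)+O(r^{-3}\,r^{7/2})$ in $Q_1$. For a small fixed $r$ and large $i$, Theorem~\ref{thm1} thus applies to $p_i^{r,\lambda}$, with uniform constants. On the ball in~\eqref{ball}, we have $|\Pi_Z^l-P|\le C\,s^{l+1}+\eps_i$. Hence $|D^l(p_i-P)(Z)|\le C\,(s+\eps_i\,s^{-l})$ for all small $s$.
\end{proof}

\section{Regularity for large and for small times}\label{Sec:Global}

Steps~1 to~4 prove Theorem~\ref{thm2}, by showing that every solution becomes flat. Step~5 proves Theorem~\ref{thm3}.

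\step{Step 1: From smallness in measure to uniform bounds.} We adapt De Giorgi's iteration, using Kolmogorov's fundamental solution as in~\cite{PP}.

\begin{lemma}\label{lem:dg}
Let $U'\Subset U$ be bounded open sets, $0<a<b$ and $M>0$. There is $\nu>0$ such that, for every solution in $U$ with $f\le M$ and $\|F\|_{C^1(U)}\le M$:
\begin{itemize}
\item[\rm(i)] if $|\{f<b\}\cap U|\le\nu$, then $f\ge a$ a.e.\ in $U'$;
\item[\rm(ii)] if $|\{f>a\}\cap U|\le\nu$, then $f\le b$ a.e.\ in $U'$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove (i). Let $k_i:=a+2^{-i}(b-a)$. Take open sets $U=U_0\Supset U_1\Supset\dots\supset U'$ with gaps of order $2^{-i}$, and let $A_i:=|\{f<k_i\}\cap U_i|$. Let $\varphi$ be smooth, equal to $1$ on $[0,k_{i+1}]$ and to $0$ on $[k_i,\infty)$, with $\|\varphi\|_{C^2}\le C^{i+1}$. Consider the three convex functions $S$ that vanish on $[k_i,\infty)$ and whose second derivatives are $(\varphi'')_+$, $(\varphi'')_-$ and $(\varphi')^2$. For each of them, we normalise $S_m$ to vanish on $[k_i,\infty)$ too.

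The left-hand side of~\eqref{entropy} is a nonpositive measure. Testing with a cut-off shows that its mass on a set halfway between $U_{i+1}$ and $U_i$ is at most $C^{i+1}A_i$. The third choice of $S$ bounds $\int|\nabla_v\varphi(f)|^2$ on that set by $C^{i+1}A_i$, since only levels $f\ge a$ are involved. The same bound holds for $\int|\nabla_v\varphi(f)|$, by the Cauchy--Schwarz inequality. Now $\varphi$ is the difference of the first two functions $S$. If $\chi$ is a suitable cut-off equal to $1$ on $U_{i+1}$, the function $u:=\chi\,\varphi(f)$ therefore satisfies
\[
(\T-\Delta_v)\,u=\nabla_v\cdot G+\mu\,,\qquad\|G\|_{\mathrm L^1}+|\mu|(\R^{1+2d})\le C^{i+1}A_i\,.
\]
Kolmogorov's kernel and its gradient with respect to the velocity of the pole belong to $\mathrm L^q$ on bounded time intervals if $1<q<1+\frac1{4d+1}$, uniformly in the pole. Hence $A_{i+1}\le\|u\|_{\mathrm L^q}^q\le C^{i+1}A_i^q$, and $A_i\to0$ if $A_0$ is small. The proof of (ii) is the same, with levels increasing from $a$ to $b$ and $\varphi$ vanishing below them.
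\end{proof}

\step{Step 2: Uniform convergence to equilibrium.} We have $\cN_F\big(\gamma\,(h-H)\big)=0$ for every constant $h$. By (C2), $p\le\gamma\,(h_0-H)_+$ for some $h_0\ge h_*$. So $f$ is bounded, supported in a fixed compact set, and has constant mass. Let $S''(s)$ increase to $m\,s^{m-2}$ in~\eqref{entropy}, and add~\eqref{eq} tested against $\gamma\,H$. We obtain the free energy inequality
\[
\frac d{dt}\iint\Big(\frac{f^m}{m-1}+\gamma\,H\,f\Big)\,dx\,dv\le-\iint_{\{f>0\}}\frac{|\nabla_vf^m+\gamma\,v\,f|^2}f\,dx\,dv\,.
\]
Hence $\nabla_vf^m+\gamma\,v\,f$ is square integrable on $\{t>1\}$.

Let $t_i\to\infty$ and $f_i:=f(t_i+\cdot)$, for $|t|<2$. Then $\T f_i=\nabla_v\cdot G_i$ with $G_i$ bounded in $\mathrm L^2$. By the averaging lemma of~\cite{DL}, the averages $\int f_i\,\psi(v)\,dv$ are relatively compact in $\mathrm L^2_{\rm loc}$ for every $\psi\in C_c^\infty$. The inequality $|a-b|^m\le|a^m-b^m|$ and the bound on $\nabla_vf_i^m$ control translations in $v$. A subsequence of $(f_i)$ thus converges in $\mathrm L^1$, and its limit $g$ satisfies
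\[
\nabla_vg^m+\gamma\,v\,g=0\,,\qquad\T g-\nabla V\cdot\nabla_vg=0\,.
\]
By the first equation, the pressure of $g$ is $(\mu(t,x)-\gamma\,|v|^2/2)_+$ for some $\mu\ge0$. Let $\varrho(\mu):=\int g\,dv$ and $\varpi(\mu):=\int g^m\,dv$. We have $\varpi'=\varrho$, $\int v\,g\,dv=0$ and $\gamma\int v\otimes v\,g\,dv=\varpi\,\mathrm{Id}$. The moments of the second equation give
\[
\partial_t\varrho=0\,,\qquad\nabla_x\varpi+\gamma\,\varrho\,\nabla V=0\,.
\]
So $\mu$ is continuous and independent of $t$, and $\mu+\gamma\,V$ is locally constant on $\{\mu>0\}$. Each component of $\{\mu>0\}$ is then a component of a sublevel set of $V$. On the torus, it is the whole torus. On $\R^d$, it contains the critical point of $V$, so there is only one component. In both cases $g$ has pressure $\gamma\,(h-H)_+$, and $h=h_*$ by conservation of mass.

The limit $g$ is continuous and does not depend on the sequence. We apply Lemma~\ref{lem:dg} to $f_i$ on finitely many small sets where $g$ is nearly constant, and conclude that
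\begin{equation}\label{unif}
\lim_{T\to\infty}\big\|p-(P_*)_+\big\|_{\mathrm L^\infty(\{t>T\})}=0\,.
\end{equation}

\step{Step 3: Convergence of the support.} We must rule out thin tails outside the equilibrium support. Fix $\kappa\in(0,1/8)$ and set $G:=H+a\,v\cdot\nabla V$. We have
\[
(v\cdot\nabla_x+F\cdot\nabla_v)\,G=-\,\gamma\,|v|^2+a\,\big(D^2V\,v\cdot v-\gamma\,v\cdot\nabla V-|\nabla V|^2\big)\,.
\]
On the compact set $\{h_*\le H\le h_0+2\}$, the pair $(v,\nabla V)$ does not vanish. For a small $a>0$, the right-hand side is therefore at most $-2\,a'<0$ on this set, and $|G-H|\le\kappa$ on $\{H\le h_0+2\}$.

Given $T$, let $h(t):=h_0+1-a'\,(t-T)$, and let $T'$ be such that $h(T+T')=h_*+4\,\kappa$. For small $\mu>0$ and $s\in(0,\kappa)$, consider
\[
\Phi:=\mu\,\big(h(t)-G\big)\quad\text{in}\quad D:=\{T<t<T+T',\ H<h_0+2,\ G>h(t)-s\}\,.
\]
On $\overline D$, we have $H\ge h_*+2\,\kappa$ and $\Phi\le\mu\,s$. In $D\cap\{\Phi>0\}$, this gives
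\[
\cN_F(\Phi)\ge\mu\,a'-\tfrac{\gamma\,d}\alpha\,\mu\,s-C\,\mu^2\ge0\,,
\]
for a choice of $\mu$ and $s$ that does not depend on $T$. Near the parts $\{t=T\}$ and $\{H=h_0+2\}$ of $\partial D$, we have $H>h_0$ and thus $p=0$. On the part $\{G=h(t)-s\}$, we have $\Phi=\mu\,s$, while $p\le\mu\,s/2$ nearby for large $T$, by~\eqref{unif}. So (C1) gives $p\le\Phi_+$ in $D$. For $t$ close to $T+T'$, this means that $p$ vanishes on $\{H\ge h_*+6\,\kappa\}$. Since $T$ is any large time and $\kappa$ is arbitrary, we infer from~\eqref{unif} that
\begin{equation}\label{asflat}
p\approx_{\eps(T)}P_*\quad\text{in }\{t>T\}\,,\qquad\text{with }\lim_{T\to\infty}\eps(T)=0\,.
\end{equation}

\step{Step 4: Proof of Theorem~\ref{thm2}.} The function $P_*+|\nabla_zP_*|$ is positive on the compact set $\{P_*\ge0\}$. Given $t_i\to\infty$, Corollary~\ref{cor:stab} applies to $p(t_i+\cdot)$ at each point of $\{0\}\times\{P_*\ge0\}$, by~\eqref{asflat}. Finitely many of the resulting neighbourhoods cover this set, and they cover the support at time $t_i$ for large $i$. As the sequence is arbitrary, this proves regularity for large times and the convergence of all derivatives.

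Consider the integral curves of $\nabla_zH$ in a thin neighbourhood of $\{H=h_*\}$. For large $t$, the derivative of $p$ along these curves is negative on $\spt f(t)$. With~\eqref{asflat}, it follows that each curve meets the free boundary exactly once. By the implicit function theorem, the free boundary is a graph over $\{H=h_*\}$ which tends to $0$ in $C^\infty$. If $D^2V>0$, then $D_z^2p$ is uniformly negative definite on $\spt f(t)$ for large $t$. The free boundary is then an embedded, connected, closed hypersurface with positive principal curvatures, and so it bounds a strictly convex body. \qed

\step{Step 5: Proof of Theorem~\ref{thm3}.} Modifying $P_0$ where it is negative, we may assume that $P_0=-1$ outside a compact set. Then $|P_0|+|\nabla_zP_0|$ lies between two positive constants. Let $(r,z_1)\in\spt f$ with $r>0$ small. Follow the characteristic through this point back to a point $(0,z_0)$, and centre there. Rescale with the parameter $r$ and with the $\lambda$ which normalises the affine Taylor polynomial of $P_0$ at $z_0$, so that $r^2/C\le\lambda\le C\sqrt r$. Let $\rho$ be the resulting normalised front, and keep the same letters for the rescaled functions. The point $(r,z_1)$ has become $(1,0)$. We now have $|F|\le C\,r\,|z|$, $|\nabla_zF|\le C\,r$ and
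\[
|P_0-\rho(0,\cdot)|\le C\,r\,\lambda^{\beta-1}\,|z|^{1+\beta}\le\eps\,(1+|z|^2)\,,\qquad\eps:=C\,r^{2\beta-1}\ge r\,.
\]
Let $\varphi:=e^{At}\,(1+|z|^2)$. For $0\le t\le2$, we have $|\cN_F(\rho)|\le C\,r\,(1+|z|)$, and so
\[
\pm\,\cN_F(\rho\pm\eps\,\varphi)\ge\eps\,\varphi\,\big(A-C-C\,\eps\,e^{2A}\big)\ge0
\]
for a large fixed $A$ and small $r$, because $\beta>1/2$. By (C2), $p\approx_{C\eps}\rho$ in $(1,0)+Q_1$.

Since $(1,0)\in\spt f$, we cannot have $\rho\equiv-1$. The point $z_0$ thus lies in a fixed compact set, and the rescaled force is $O(r)$ in $C^{N_0}\big((1,0)+Q_1\big)$. The front $\rho(1+t,z)$ has size between two absolute constants. If $r$ is small, independently of $z_1$, Theorem~\ref{thm1} applies and shows that $(r,z_1)$ is regular. \qed

\end{document}
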